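\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[$L_p$-Brunn-Minkowski inequality for isotropic bodies]{$L_p$-Brunn-Minkowski inequality for isotropic convex bodies and $p\in(-c,0)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log-Brunn-Minkowski inequality is now known for centered convex bodies, and boxes show that it does not extend to any $p<0$. We prove that the obstruction lies only in the relative position of the bodies. There is an absolute constant $c>0$ such that, in every dimension, the $L_p$-Brunn-Minkowski and $L_p$ Minkowski inequalities hold for $p\in(-c,0)$ and all centered convex bodies with proportional covariance matrices. No symmetry or regularity is assumed. In the same range, a centered solution of the $L_p$ Minkowski problem is determined by the shape of its ellipsoid of inertia. The range is optimal up to the value of $c$.
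\end{abstract}

\maketitle

\section{Introduction}

By the Brunn-Minkowski inequality, $V^{1/n}$ is concave along Minkowski combinations of convex bodies in $\R^n$, $n\ge2$. Its $L_p$ versions replace the arithmetic mean of the support functions by a power mean. For a positive continuous function $h$ on $S^{n-1}$ let
$$[h]=\{x\in\R^n:\ x\cdot u\le h(u)\ \text{for all } u\in S^{n-1}\}.$$
For convex bodies $K,L$ with the origin in their interiors put
$$(1-\lambda)\cdot K+_p\lambda\cdot L=\big[\big((1-\lambda)h_K^p+\lambda h_L^p\big)^{1/p}\big].$$
The $L_p$-Brunn-Minkowski inequality reads
\begin{equation}\label{lpbm}
V\big((1-\lambda)\cdot K+_p\lambda\cdot L\big)\ge\Big((1-\lambda)V(K)^{\frac pn}+\lambda V(L)^{\frac pn}\Big)^{\frac np},
\end{equation}
with geometric means when $p=0$. It becomes stronger as $p$ decreases.

Firey \cite{F} proved \eqref{lpbm} for $p>1$. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} conjectured it for origin-symmetric bodies and $p\ge0$, and settled the planar case. For $p\in(1-c/n^{3/2},1)$ a local version is due to Kolesnikov and Milman \cite{KM}. Chen, Huang, Li and Liu \cite{CHLL} made it global, and obtained the corresponding $L_p$ Minkowski inequality and uniqueness theorem; see also \cite{P}. The full conjecture was proved in \cite{O}. Liu, Sun and Xiong then extended it to \emph{centered} bodies, those with centroid at the origin, by means of the following statement.

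\begin{theorem}[\cite{LSX} Liu, Sun, Xiong]\label{lsx}
In every dimension, the functional
$$u\longmapsto\min_{\xi\in\R^n}\log\int_{[e^u]}e^{\xi\cdot x}dx$$
is concave on $C(S^{n-1})$.
\end{theorem}

For $p<0$, inequality \eqref{lpbm} fails already for parallel boxes, and a generic even measure is the $L_p$ surface area measure of infinitely many symmetric bodies \cite{FHS}. Positive results are known under curvature pinching \cite{M,IM}, and for bodies that share a large symmetry group.

\begin{theorem}[\cite{Sh} Shan]\label{shan}
If $K,L$ are invariant under the same irreducible subgroup of $O(n)$, then \eqref{lpbm} holds for $-(10n)^{-300n}<p<0$. For every $p<-2$ it fails for some such pair.
\end{theorem}

We show that no group is needed and that the range of $p$ does not shrink with the dimension. For a centered body let
$$\Cov(K)=\frac1{V(K)}\int_Kx\otimes x\,dx,$$
and call $K$ \emph{isotropic} if $\Cov(K)=I$. Write $S_K$ for the surface area measure and $d\bar V_K=h_KdS_K/(nV(K))$ for the normalised cone volume measure. In the four statements below, $c_0>0$ is an absolute constant.

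\begin{theorem}[Uniqueness for $L_p$ Minkowski problem]\label{main1}
Let $p\in(-c_0,0)$, and let $K,L$ be centered convex bodies with proportional covariance matrices. If $h_K^{1-p}dS_K=h_L^{1-p}dS_L$, then $K=L$.
\end{theorem}

Taking $L=-K$, we see that centered solutions with even data are origin-symmetric. Theorem \ref{main1} comes from the next inequality.

\begin{theorem}[$L_p$ Minkowski inequality]\label{main2}
Let $p\in(-c_0,0)$, and let $K,L$ be centered convex bodies with proportional covariance matrices. Then
\begin{equation}\label{lpm}
\left(\int_{S^{n-1}}\Big(\frac{h_L}{h_K}\Big)^pd\bar V_K\right)^{\frac1p}\ge\Big(\frac{V(L)}{V(K)}\Big)^{\frac1n},
\end{equation}
with equality if and only if $K$ and $L$ are dilates.
\end{theorem}

Both theorems rest on our main result.

\begin{theorem}[$L_p$-Brunn-Minkowski inequality]\label{main3}
Let $p\in(-c_0,0)$. For all isotropic convex bodies $K,L\subset\R^n$ and all $\lambda\in[0,1]$,
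$$V\big((1-\lambda)\cdot K+_p\lambda\cdot L\big)\ge V(K)^{1-\lambda}V(L)^\lambda.$$
\end{theorem}

\begin{corollary}\label{main4}
For $p\in(-c_0,0)$, inequality \eqref{lpbm} holds for all centered convex bodies with proportional covariance matrices. For $0<\lambda<1$, equality holds if and only if they are dilates.
\end{corollary}

\begin{remark}
Any two convex bodies satisfy this hypothesis once they are centered and a suitable linear map is applied to one of them. Bodies invariant under irreducible groups satisfy it automatically, even if the two groups differ. Hence Theorem \ref{shan} forces $c_0\le2$, so our range is optimal up to an absolute factor. We do not determine the best $c_0$.
\end{remark}

Besides Theorem \ref{lsx} we use one more recent result. It is also a special case of the Kannan-Lov\'asz-Simonovits inequality \cite{BKL}.

\begin{theorem}[\cite{L} Letwin]\label{letwin}
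If $X$ is a log-concave random vector with mean $0$ and covariance $I$, then $\operatorname{Var}(BX\cdot X)\le C\tr B^2$ for all symmetric matrices $B$, where $C$ is an absolute constant.
\end{theorem}

An input of this strength is to be expected. When $L$ is a ball, Theorem \ref{main3} gives $V(K)^{1/n}\ge4^{1/p}V(L)^{1/n}$, which is the slicing theorem \cite{KL}.

The method is Eldan's stochastic localization \cite{E}. Its affine invariant normalisation, the role of third moments, and the idea of driving two measures by one Brownian motion in order to study the Brunn-Minkowski deficit all come from that paper. What we add is an analysis of the boundary measure along the process, combined with Theorem \ref{lsx}.

Section 2 contains the proof of Theorem \ref{main3}. The other results are deduced from it in Section 3.

\section{Proof of Theorem \ref{main3}}

The proof has four steps.
\begin{itemize}
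\item 1. We replace $\log V([h])$ by a smaller concave functional $\Phi(h)$, the entropy of a measure $\mu_h$ on $[h]$ whose covariance is at most $I$ (Lemma \ref{basic}).
\item 2. We localize $\mu_h$ together with the uniform measure on $K$, and control their covariances by a Brunn-Minkowski deficit (Lemmas \ref{tensor}--\ref{cov}).
\item 3. Seen from a boundary point of $[h]$, the barycenter of the localized $K$ drifts towards that point at a known speed. This bounds the part of the boundary where $h_K<h$. It also improves the log-Brunn-Minkowski inequality by a fixed fraction of the Brunn-Minkowski deficit (Lemmas \ref{drift}--\ref{gain}).
\item 4. We use this surplus to shrink the geometric mean to a mean of negative order (Lemma \ref{shrink}).
\end{itemize}

Throughout, $C$ denotes absolute constants, and $o(t)$ denotes absolute functions with $o(t)/t\to0$ as $t\to0$. The norm $|\cdot|$ is Euclidean or Hilbert-Schmidt, and $H(\mu)=-\int f\log f$ is the entropy of a probability measure with density $f$. We often use that $h_{[h]}=h$ almost everywhere for $S_{[h]}$, see \cite[Section 7.5]{Sch}.

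For a symmetric matrix $\Theta\ge0$ and a positive $h\in C(S^{n-1})$, define
$$\Phi_\Theta(h)=\min_\xi\log\int_{[h]}e^{\xi\cdot x-\frac12\Theta x\cdot x}dx,\qquad
\Phi(h)=\min_{\Theta\ge0}\Big\{\Phi_\Theta(h)+\tfrac12\tr\Theta\Big\}.$$
By Jensen's inequality, the logarithm is at least $H(\mu')+\int(\xi\cdot x-\frac12\Theta x\cdot x)\,d\mu'$ for any probability density $\mu'$ on $[h]$. Uniform measures on small balls near the origin show that the minima are attained. For centered $\mu'$ we get
\begin{equation}\label{gibbs}
H(\mu')-\tfrac12\tr(\Theta\Cov\mu')\le\Phi_\Theta(h).
\end{equation}
Thus $\Phi(h)\le\log V([h])$, with equality if $[h]$ is isotropic.

Call a probability measure $\mu$ on a convex body $M$ \emph{quadratic} if its density is $e^{-\psi}1_M$, where $\psi$ is a convex polynomial of degree at most two. The pair $(\xi,\Theta)$ attaining $\Phi(h)$ defines a quadratic measure $\mu_h$ on $[h]$. By the first order conditions, $\mu_h$ is centered and $\tr\big(\Theta(I-\Cov\mu_h)\big)=0$, and
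\begin{equation}\label{muh}
\Cov\mu_h\le I,\qquad \Phi(h)=\psi(0)+\tfrac12\tr\Theta=H(\mu_h).
\end{equation}

Let $\mu$ be quadratic on $M$, with barycenter $a$, covariance $P$ and $\Theta=D^2\psi$. Let $\nu$ be the outer unit normal, and define two measures on $\partial M$ by
$$d\sigma=e^{-\psi}d\mathcal H^{n-1},\qquad d\cV=(x-a)\cdot\nu\,d\sigma=h_{M-a}\,d\sigma.$$
Here and below, functions on the sphere are evaluated at $\nu$. The divergence theorem gives
\begin{equation}\label{div}
\int\nu\,d\sigma=-\nabla\psi(a),\qquad \cV(\partial M)=n-\tr(\Theta P)\le n.
\end{equation}

\begin{lemma}\label{basic}
$\Phi_\Theta$ and $\Phi$ are nondecreasing and concave in $\log h$, hence also concave in $h$. For $\mu$ as above, every positive $k\in C(S^{n-1})$ and every $z\in\R^n$,
\begin{gather}
\Phi_\Theta(k)\le\psi(a)+\int\log\frac{k}{h_{M-a}}\,d\cV,\label{first}\\
\int\Big(\frac{z\cdot\nu}{h_{M-a}}\Big)^2d\cV\le P^{-1}z\cdot z.\label{vec}
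\end{gather}
In particular, for $\mu=\mu_h$,
\begin{equation}\label{first2}
\Phi(k)\le\Phi(h)+\int\log\frac kh\,d\cV.
\end{equation}
\end{lemma}

\begin{proof}
We lift the weight to a higher dimension, as in \cite{Sa}. Associate with $h$ the convex body
$$\widetilde h=\Big\{(x,y)\in[h]\times\R^j:\ |y|\le1-\frac{\Theta x\cdot x}{2j}\Big\}.$$
The $L_0$ combination of $\widetilde h$ and $\widetilde k$ lies in their Minkowski combination and in $[h^{1-\lambda}k^\lambda]\times\R^j$. So it lies in the body associated with $h^{1-\lambda}k^\lambda$. For each associated body, the minimising $\xi$ has no $y$-component, by symmetry. Theorem \ref{lsx} therefore gives concavity for the weight $(1-\Theta x\cdot x/2j)_+^j$. Letting $j\to\infty$ proves it for $\Phi_\Theta$, and $\Phi$ is a minimum of concave functionals.

Now assume $a=0$, so that $\Phi_\Theta(h_M)=\psi(0)$. In the direction of a point $x\in\partial M$, the radial function of $[h_M^{1-\epsilon}k^\epsilon]$ is at most $|x|(k/h_M)^\epsilon(\nu)$. Keeping $\xi$ fixed and integrating in polar coordinates, we get
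$$\Phi_\Theta(h_M^{1-\epsilon}k^\epsilon)\le\psi(0)+\epsilon\int\log\frac k{h_M}\,d\cV+O(\epsilon^2).$$
Concavity gives \eqref{first}, and \eqref{first2} follows from \eqref{muh}.

The measure $(1+\epsilon P^{-1}z\cdot x)\mu$ has barycenter $\epsilon z$. Applying \eqref{gibbs} and \eqref{first} to its centered translate yields
$$\psi(\epsilon z)-\frac{\epsilon^2}2P^{-1}z\cdot z+O(\epsilon^3)\le\psi(0)+\int\log\Big(1-\frac{\epsilon z\cdot\nu}{h_M}\Big)d\cV.$$
Add these inequalities for $\epsilon$ and $-\epsilon$, use the convexity of $\psi$, and let $\epsilon\to0$. This gives \eqref{vec}.
\end{proof}

Next we set up the localization. Let $\mu,\mu'$ be quadratic measures on $M,K$. We construct random quadratic measures $\mu_t,\mu_t'$, with barycenters $a_t,b_t$, covariances $P_t,Q_t$ and third central moment tensors $\kappa_t,\kappa_t'$. Put
$$G=P+Q,\qquad D=P-Q,\qquad F=\kappa-\kappa'.$$
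At a given time, call linear coordinates \emph{adapted} if $G=I$ and $P,Q,D$ are diagonal, with entries $p_i,q_i,d_i$. Define
$$A=G^{-1/2}f(G^{-1/2}QG^{-1/2})G^{-1/2},\qquad f(q)=\frac1{\max(q,1/3)}.$$
This matrix transforms like $G^{-1}$ under changes of coordinates. In adapted coordinates it is diagonal, and
\begin{equation}\label{A}
I\le A\le3I,\qquad|p_iA_{ii}-1|\le C|d_i|,\qquad|q_iA_{ii}-1|\le C(d_i)_+^3.
\end{equation}

Let $w_t$ be a standard Brownian motion in $\R^n$. Put $dW=A^{1/2}dw$ and $\Omega_t=\int_0^tA_sds$, and write $|v|_A^2=Av\cdot v$. For a path $c_s$ define
$$\omega_t^c(x)=\exp\Big(\int_0^t(x-c_s)\cdot dW_s-\frac12\int_0^t|x-c_s|_{A_s}^2ds\Big).$$
The process is $\mu_t=\omega^a_t\mu$, $\mu'_t=\omega^b_t\mu'$. As in \cite{E}, this is a finite system of stochastic differential equations, with locally Lipschitz coefficients, for the linear and quadratic coefficients of the two exponents. Since $d\mu_t=(x-a_t)\cdot dW\,\mu_t$, the total mass stays equal to one, and likewise for $\mu_t'$. We write $\psi_t,\sigma_t,\cV_t$ for the objects associated with $\mu_t$, so that $\sigma_t=\omega_t^a\sigma$.

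Let $\cL$ denote the drift of a process. It\^o's formula gives
\begin{equation}\label{ito}
da=P\,dW,\qquad dP=\sum_kX_kdw_k-PAP\,dt,\qquad\cL\kappa=-(PA)*\kappa.
\end{equation}
Here $X_k=\kappa(A^{1/2}e_k)$ is the contraction of $\kappa$ with $A^{1/2}e_k$, and $B*\kappa$ is the sum of the actions of $B$ on the three indices. The same formulas hold for $\mu_t'$, with $Y_k=\kappa'(A^{1/2}e_k)$ in place of $X_k$. Put $Z_k=X_k+Y_k$.

For a centered log-concave measure with covariance $I$, the matrix $B=\kappa(e)$ satisfies $|B|^2=\E[(X\cdot e)(BX\cdot X)]$. Hence $|\kappa(e)|\le C|e|$ by Theorem \ref{letwin}. This bound persists when the covariance is at most $I$. Since $\kappa,\kappa'$ are symmetric tensors, it follows that in adapted coordinates
\begin{equation}\label{third}
\sum_k(P^{-\frac12}X_kP^{-\frac12})^2\le CI,\qquad\sum_kX_k^2\le CP,\qquad\sum_kY_k^2\le CI.
\end{equation}

By \eqref{A}--\eqref{third}, the drift and volatility of $\log\det P$ are bounded in terms of $n$. As $P$ is bounded, the process does not explode, and $\sup_{s\le t}|P_s^{-1}|$ has moments of all orders. Also $\sigma_t(\partial M)^2\le n\tr P_t^{-1}$, by \eqref{div} and \eqref{vec}. Therefore $\E\sigma_t=\sigma$, and all the stochastic integrals discarded below have mean zero.

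For a tensor $T$, let $|T|_G$ and $|T|_P$ be its norms in coordinates where $G=I$ and $P=I$, respectively. Normals transform as covectors. For a linear map $B$ we have $|B|_P=|P^{-1/2}BP^{1/2}|$.

\begin{lemma}\label{tensor}
Let $T$ be a tensor process of order at most three, with $dT=\sum_kR_kdw_k+U\,dt$. For either of the norms $|\cdot|_*=|\cdot|_G$ and $|\cdot|_*=|\cdot|_P$,
$$\Big|\cL|T|_*^2-\sum_k|R_k|_*^2\Big|\le\frac12\sum_k|R_k|_*^2+C|T|_*^2+|U|_*^2.$$
\end{lemma}

\begin{proof}
Choose coordinates in which the metric, $G$ or $P$, equals $I$ at the given time. Its drift has operator norm at most $3$. By \eqref{third}, its noise coefficients $H_k$ satisfy $\sum H_k^2\le CI$. Thus $\sum_k|H_k^{(j)}T|^2\le C|T|^2$, where $H_k^{(j)}$ acts on the $j$-th index.

Apart from $\sum|R_k|^2+2\langle U,T\rangle$, It\^o's formula contains boundedly many terms of three kinds. Those coming from the drift of the metric are at most $C|T|^2$ in absolute value. The others are bounded multiples of $\sum_k\langle H_k^{(j)}T,R_k\rangle$ and $\sum_k\langle H_k^{(i)}T,H_k^{(j)}T\rangle$. The Cauchy-Schwarz inequality completes the proof.
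\end{proof}

This lets us pass from the constant vector fields in \eqref{vec} to linear ones.

\begin{lemma}\label{trace}
For every quadratic measure, every bounded measurable $g$ on $\partial M$ and every linear map $B$,
$$\Big|\int g\,\nu\cdot B(x-a)\,d\sigma\Big|\le C|B|_P\Big(\int g^2d\cV\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Run the process with $\mu'=\mu$, so that $A=P^{-1}$. Put
$$\eta_t=\int g\nu\,d\sigma_t,\qquad T_t=\int g\,\nu\otimes(x-a_t)\,d\sigma_t.$$
Then $d\eta=T\,dW$ and $\cL T=-T$. Taking the trace of the last identity, with $g^2$ in place of $g$, gives $\E\int g^2d\cV_t=e^{-t}\int g^2d\cV$. By \eqref{vec} and duality, $|\eta_t|_P^2\le\int g^2d\cV_t$. Lemma \ref{tensor}, applied to $\eta$, now yields
$$\frac12\int_0^1\E|T_t|_P^2\,dt\le\E|\eta_1|_P^2+C\int_0^1\E|\eta_t|_P^2\,dt\le C\int g^2d\cV.$$
Applied to $T$, it yields $\E|T_t|_P^2\ge e^{-Ct}|T_0|_P^2$. Hence $|T_0|_P^2\le C\int g^2d\cV$, which is the claim.
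\end{proof}

In the next four lemmas, $K$ is isotropic, $\mu'$ is the uniform probability measure on $K$, $M=[h]$ and $\mu=\mu_h$. We put
$$r=\frac{h_K}{h_M},\qquad N=\Phi\Big(\frac{h_M+h_K}2\Big)-\frac{\Phi(h)+\log V(K)}2,\qquad\gamma(t)=\E|D_t|_G^2.$$
Note that $N\ge0$ by concavity.

\begin{lemma}\label{cov}
We have $\int_0^\infty\gamma\le CN$. Moreover, for all $t\ge0$,
$$\gamma(t)+\E|F_t|_G^2\le CN,\qquad\E\sum_i(d_i)_+^6\le Ct^2N.$$
\end{lemma}

\begin{proof}
Let $z=a-b$ and $c=(a+b)/2$. Then
$$\log\omega_t^c\Big(\frac{x+y}2\Big)=\frac{\log\omega_t^a(x)+\log\omega_t^b(y)}2+\Delta(x-y),$$
where $\Delta(v)=\frac18\int_0^t|v-z_s|_{A_s}^2ds$. By convexity, with $l=\nabla\Delta(z_t)$,
$$\Delta(x-y)\ge\Delta(z_t)+l\cdot(x-a_t)-l\cdot(y-b_t).$$
Let $(\xi,\Theta)$ attain $\Phi(\frac{h_M+h_K}2)$, and put $k(x)=\exp(\xi\cdot x-\frac12\Theta x\cdot x+\frac12\tr\Theta)$. Apply the Pr\'ekopa-Leindler inequality to the functions $k\omega_t^ae^{2l\cdot(x-a_t)}1_M$ and $k\omega_t^be^{-2l\cdot(y-b_t)}1_K$, and then Jensen's inequality for $\mu_t$ and $\mu_t'$. If $f,f'$ denote the densities of $\mu,\mu'$, we obtain
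$$\log\int_{\frac{M+K}2}k\omega_t^c\ge\Delta(z_t)+\frac12\int\log\frac kf\,d\mu_t+\frac12\int\log\frac k{f'}\,d\mu_t'.$$
Now take expectations. We have $\E\omega_t^c\le1$, because $\omega^c_t(x)$ is a positive local martingale. Both $\mu$ and $\mu'$ are centered with covariance at most $I$, so $\log k$ has nonnegative integral against each. Hence $\E\Delta(z_t)\le N$. Since $dz=D\,dW$ and $t$ is arbitrary, this says that
$$\int_0^\infty\E\tr(\Omega DAD)\,ds\le8N.$$

The map $(D,G)\mapsto DG^{-1}D$ is jointly matrix convex. In adapted coordinates, $\cL D=-AD$ and $\cL G\le0$. Therefore $\cL(DG^{-1}D)\ge-6DG^{-1}D$, and the function $u(t)=\E\tr(\Omega DG^{-1}D)$ satisfies $u'\ge\gamma-6u$. Since $A\ge G^{-1}$, we also have $\int_0^\infty u\le8N$. Integrating up to times at which $u$ tends to zero gives $\int_0^\infty\gamma\le48N$.

Put $\gamma_1=\E|F|_G^2$. In adapted coordinates $\sum|X_k-Y_k|^2\ge|F|^2$, and
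$$|\cL F|=|(PA)*F+(DA)*\kappa'|\le C(|F|+|D|).$$
So Lemma \ref{tensor} gives
$$\gamma'\ge\tfrac12\gamma_1-C\gamma,\qquad(\gamma+\gamma_1)'\ge-C(\gamma+\gamma_1).$$
The first inequality implies $\gamma(t)\le C\int_t^{t+1}\gamma\le CN$, and then $\int_t^{t+1}\gamma_1\le CN$. The second now implies $\gamma_1(t)\le CN$.

Finally, the $d_i\in[-1,1]$ are the eigenvalues of $G^{-1/2}DG^{-1/2}$. In coordinates adapted at the given time, this matrix has noise coefficients
$$U_k=X_k-Y_k-\tfrac12(Z_kD+DZ_k).$$
Its drift is a fixed linear combination of $\cL D$, $(\cL G)D$, $\sum Z_k^2D$, $\sum Z_kDZ_k$, $\sum Z_k(X_k-Y_k)$ and their transposes. By \eqref{third}, $\sum U_k^2\le CI$ and the drift has operator norm at most $C$. For $\phi(x)=x_+^j$ with $j=4,6$, the function $\phi''$ is convex, and so
$$\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}\tr\phi(D+\epsilon U)=\sum_{i,l}\frac{\phi'(d_i)-\phi'(d_l)}{d_i-d_l}U_{il}^2\le\tr\big(\phi''(D)U^2\big).$$
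Thus $u_j=\E\sum_i(d_i)_+^j$ satisfies $u_j'\le Cu_{j-2}$. We have $u_j(0)=0$, because $P_0\le I=Q_0$. Since $u_2\le\gamma\le CN$, we conclude that $u_6\le Ct^2N$.
\end{proof}

We turn to the boundary. For a bounded measurable $g$ on $\partial M$, define
$$v_t(g)=\E\int g\,d\cV_t,\qquad\beta_t(g)=\E\int g\,b_t\cdot\nu\,d\sigma_t,\qquad\|g\|_t^2=\int g^2d\cV+t^2N\|g\|_\infty^2.$$
Put $\ell_t(B)=\int g\,\nu\cdot B(x-a_t)\,d\sigma_t$ and
$$\zeta_t(g)=\E\,\ell_t(PA-I),\qquad\chi_t(g)=\E\,\ell_t(QA-I).$$
For a constant $B$, It\^o's formula gives $\cL\ell_t(B)=-\ell_t(BPA)$. It also shows that $\int g\,b_t\cdot\nu\,d\sigma_t$ has drift $\ell_t(QA)$. Hence
\begin{equation}\label{ode}
v_t'=-v_t-\zeta_t,\qquad\beta_t'=v_t+\chi_t,\qquad\beta_0=0.
\end{equation}
A linear map that is diagonal in adapted coordinates has $|B|_P=|B|_G$. So \eqref{A} and Lemmas \ref{trace}, \ref{cov} give
\begin{equation}\label{zeta}
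|\zeta_t(g)|+|\chi_t(g)|\le C\sqrt{\gamma(t)v_t(g^2)},\qquad|\chi_t(g)|\le Ct\sqrt{Nv_t(g^2)}.
\end{equation}
Observe that $v_0$ and $\zeta_0$ are the same for all isotropic bodies $K$, since $Q_0=I$.

\begin{lemma}\label{drift}
For $0<t\le1$,
\begin{align}
|\beta_t(g)-(1-e^{-t})v_0(g)|&\le Ct^2\sqrt N\|g\|_t,\label{beta}\\
|v_t(g)-e^{-t}v_0(g)+(1-e^{-t})\zeta_0(g)|&\le o(t)\sqrt N\|g\|_t.\label{v}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ode} and \eqref{zeta}, $\frac d{ds}v_s(g^2)\le C\|g\|_\infty\sqrt{Nv_s(g^2)}$. Hence $v_s(g^2)\le C\|g\|_t^2$ for $s\le t$. Inserting this in \eqref{zeta} and integrating \eqref{ode} proves \eqref{beta}.

For \eqref{v} it suffices to show that, for every $\epsilon\in(0,1)$,
\begin{equation}\label{cont}
|\zeta_t(g)-\zeta_0(g)|\le(C\epsilon+C_\epsilon\sqrt t)\sqrt N\|g\|_t,
\end{equation}
where $C_\epsilon$ depends only on $\epsilon$. Put $\Pi=PG^{-1}$. Then $PA-I=\phi(\Pi)$ with $\phi(x)=x/\max(1-x,1/3)-1$. Since $\phi(x)/(2x-1)$ extends continuously to $[0,1]$, there is a polynomial $\pi$ with $|\phi(x)-\pi(x)|\le\epsilon|2x-1|$ on $[0,1]$. Let $B_t=\pi(\Pi_t)$. By Lemmas \ref{trace} and \ref{cov},
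$$|\zeta_t(g)-\zeta_0(g)|\le C\epsilon\sqrt N\|g\|_t+|\E\ell_t(B_0)-\ell_0(B_0)|+|\E\ell_t(B_t-B_0)|.$$
Lemma \ref{tensor}, applied to the constant tensor $B_0$, gives $\E|B_0|_{P_s}^2\le C\gamma(0)\le CN$ for $s\le1$. As $\cL\ell_s(B_0)=-\ell_s(B_0PA)$, the middle term is at most $Ct\sqrt N\|g\|_t$. For the last term we need
\begin{equation}\label{Bt}
\E|B_t-B_0|_{P_t}^2\le C_\epsilon tN.
\end{equation}

In adapted coordinates,
\begin{gather*}
d\Pi=\sum_kR_kdw_k-\Big(PQAD+\sum_kR_kZ_k\Big)dt,\\
R_k=QX_k-PY_k=Q(X_k-Y_k)-DY_k.
\end{gather*}
Put $J_k=P^{-1/2}R_k$. By \eqref{third}, the first expression for $R_k$ gives $\sum J_kJ_k^T\le CI$, and the second gives $\sum|R_k|^2\le C(|D|^2+|F|^2)$. Consider the contribution of the $i$-th rows to $\sum|J_k|^2$. If $p_i<1/4$, it is at most $C\le4Cd_i^2$. Otherwise it is at most four times their contribution to $\sum|R_k|^2$. Hence
$$\sum_k|J_k|^2\le C(|D|^2+|F|^2).$$
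Conjugation by $P^{1/2}$ leaves $\Pi$ and $PQAD$ unchanged. It turns $R_k$ into $J_kP^{1/2}$ and $\sum R_kZ_k$ into $(\sum J_kZ_k)P^{1/2}$. We use the inequality
$$\Big|\sum_kU_kU_k'\Big|^2\le\Big\|\sum_kU_kU_k^T\Big\|_{op}\sum_k|U_k'|^2$$
and its transpose. They show that each of
$$\sum_k|R_k|_P^2,\qquad|\cL\Pi|_P^2,\qquad\Big|\sum_kR_k\Pi^jR_k\Big|_P^2\quad(j\ge0)$$
is at most $C(|D|_G^2+|F|_G^2)$. By the product rule, the noise coefficients and the drift of $\pi(\Pi)$ obey the same bound, with constant $C_\epsilon$. Lemmas \ref{tensor} and \ref{cov} now give
$$\frac d{dt}\E|B_t-B_0|_{P_t}^2\le C\,\E|B_t-B_0|_{P_t}^2+C_\epsilon N.$$
This proves \eqref{Bt}, and hence \eqref{cont}.
\end{proof}

The first consequence is that $r$ is rarely small. Put $\varphi(r)=(1-r)_+^2/r$.

\begin{lemma}\label{tail}
We have $\cV(r\le\delta)\le C\delta^2N$ for $0<\delta\le\frac14$, and $\int\varphi(r)\,d\cV\le CN$.
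\end{lemma}

\begin{proof}
Since $b_t\in K$ and $\E\sigma_t=\sigma$,
\begin{equation}\label{inK}
\beta_t(g)\le\int gr\,d\cV\qquad\text{for }g\ge0.
\end{equation}
Take $t=4\delta$ and $g=1_{\{r\le\delta\}}$, and write $v=\cV(r\le\delta)$. Since $1-e^{-t}\ge t/2$, \eqref{beta} and \eqref{inK} give $tv/4\le Ct^2\sqrt{N(v+t^2N)}$. Thus $v\le Ct^2N$.

Next take $g=(1-r)_+\le1$ and $y(t)=v_t(g^2)$. By \eqref{ode} and \eqref{zeta},
$$y'\le-y+C\sqrt{\gamma y}\le-\tfrac12y+C\gamma,$$
so $\int_0^\infty y\le2y(0)+CN$. By \eqref{inK}, \eqref{ode} and \eqref{div},
\begin{align*}
y(0)=\int g(1-r)\,d\cV&\le v_0(g)-\beta_t(g)=v_t(g)+\int_0^t(\zeta_s-\chi_s)(g)\,ds\\
&\le\sqrt{ny(t)}+C\sqrt{N(y(0)+N)}.
\end{align*}
As $\liminf_{t\to\infty}y(t)=0$, we get $\int(1-r)_+^2d\cV\le CN$. This bounds the integral of $\varphi(r)$ over $\{r>\frac14\}$. The first assertion bounds the integral over $\{r\le\frac14\}$.
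\end{proof}

Now we apply \eqref{first} to the localized measures and average.

\begin{lemma}\label{key}
For every bounded measurable $\theta$ on $\partial M$ and every $t\ge0$,
$$\log V(K)-\Phi(h)\le\int(re^{-\theta}-1)\,d\cV+\beta_t(1-e^{-\theta})+v_t(\theta).$$
\end{lemma}

\begin{proof}
Put $z=a-b$, $r_t=h_{K-b_t}/h_{M-a_t}$ and $\Theta_t=D^2\psi_t\ge\Omega_t$. By \eqref{gibbs} and \eqref{first},
$$H(\mu_t')-\tfrac12\tr(\Theta_tQ_t)-\psi_t(a_t)\le\int\log r_t\,d\cV_t\le\int(\theta+r_te^{-\theta}-1)\,d\cV_t.$$
Expanding the polynomial $\psi_t$ at $a_t$ and using \eqref{div}, we have
$$\int\psi_t\,d\mu_t'=\psi_t(a_t)+\int z_t\cdot\nu\,d\sigma_t+\tfrac12\Theta_tz_t\cdot z_t+\tfrac12\tr(\Theta_tQ_t).$$
Also $\int z_t\cdot\nu\,d\sigma_t=\int(r_t-1)\,d\cV_t-\int(h_K-h_M)\,d\sigma_t$. Therefore
\begin{equation}\label{pathwise}
\begin{split}
H(\mu_t')&-\int\psi_t\,d\mu_t'+\tfrac12\Theta_tz_t\cdot z_t\\
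&\le\int\big(\theta-(1-e^{-\theta})r_t\big)d\cV_t+\int(h_K-h_M)\,d\sigma_t.
\end{split}
\end{equation}
Since $r_t\,d\cV_t=(h_K-b_t\cdot\nu)\,d\sigma_t$, the expectation of the right side of \eqref{pathwise} is the right side in the lemma.

The first two terms on the left of \eqref{pathwise} add up to
$$\log V(K)-\int\psi_0\,d\mu_t'-\int\log\frac{\omega_t^b}{\omega_t^a}\,d\mu_t'.$$
Here $\E\int\psi_0\,d\mu_t'=\int\psi_0\,d\mu'=\Phi(h)$, by \eqref{muh} and the isotropy of $K$. Moreover,
$$\int\log\frac{\omega_t^b}{\omega_t^a}\,d\mu_t'=\int_0^tz_s\cdot dW_s+\int_0^t\Big(\tfrac12|z_s|_{A_s}^2-A_sz_s\cdot(b_t-b_s)\Big)ds.$$
As $b$ and $z$ are martingales, the expectation of this expression is
$$\frac12\int_0^t\E|z_s|_{A_s}^2ds\le\frac12\int_0^t\E|z_t|_{A_s}^2ds\le\frac12\E\,\Theta_tz_t\cdot z_t.$$
So the left side of \eqref{pathwise} has expectation at least $\log V(K)-\Phi(h)$.
\end{proof}

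From now on, $K$ and $L$ are both isotropic. Put
\begin{gather*}
m(\lambda)=(1-\lambda)\log V(K)+\lambda\log V(L),\qquad\rho=\frac12\log\frac{h_K}{h_L},\\
\cE=\Phi\Big(\frac{h_K+h_L}2\Big)-m(\tfrac12),\qquad\Psi_\lambda(h)=4\cE+m(\lambda)-\Phi(h).
\end{gather*}
The concave function $s\mapsto\Phi((1-s)h_K+sh_L)-m(s)$ vanishes at $0$ and $1$, so it takes values in $[0,2\cE]$. Write $N_K,N_L$ for the quantity $N$ formed with $K$ and with $L$. Using the values $s=\lambda/2$ and $s=(1+\lambda)/2$, we obtain
\begin{equation}\label{N}
0\le N_K,N_L\le\tfrac12\Psi_\lambda(h)\qquad\text{whenever }h\le(1-\lambda)h_K+\lambda h_L.
\end{equation}

\begin{lemma}\label{gain}
There is an absolute constant $c_1\in(0,1)$ such that
$$\Phi\big(\sqrt{h_Kh_L}\big)\ge m(\tfrac12)+c_1\cE.$$
\end{lemma}

\begin{proof}
Let $h=\sqrt{h_Kh_L}$, let $\cV$ belong to $\mu_h$, and put
$$\mathcal D=\Phi(h)-m(\tfrac12)\ge0,\qquad\mathcal G=\int(\cosh\rho-1)\,d\cV.$$
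By \eqref{N}, $N_K,N_L\le2\cE$. Almost everywhere for $\cV$, the ratio $r$ equals $e^\rho$ for $K$ and $e^{-\rho}$ for $L$. Lemma \ref{tail}, applied to both bodies, gives for $0<t\le\frac14$
\begin{equation}\label{Gtail}
\mathcal G\le C\cE,\qquad\int_{\{e^{|\rho|}\ge1/t\}}e^{|\rho|}d\cV\le Ct\cE.
\end{equation}
Let $\theta$ be $\rho$ truncated at the levels $\pm\log(1/t)$. We have $\theta^2\le2(\cosh\rho-1)$ and $(1-e^{\mp\theta})^2\le\frac2t(\cosh\rho-1)$. So for either body,
$$\|\theta\|_t^2\le C\cE,\qquad\|1-e^{\mp\theta}\|_t^2\le C\cE/t.$$

Apply Lemma \ref{key} to $K$ with $\theta$ and to $L$ with $-\theta$. Add the results and use Lemma \ref{drift}. The two processes are different, but they have the same $v_0$ and $\zeta_0$. Hence the main terms coming from \eqref{v} cancel, and we obtain
$$-\mathcal D\le\int\big(\cosh(\rho-\theta)-1\big)d\cV-(1-e^{-t})\int(\cosh\theta-1)\,d\cV+o(t)\cE.$$
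By \eqref{Gtail}, the first integral is at most $Ct^2\cE$, and the second is at least $\mathcal G-Ct\cE$. Thus $\mathcal D\ge t\mathcal G-o(t)\cE$.

On the other hand, \eqref{first2} gives $\cE\le\mathcal D+\int\log\cosh\rho\,d\cV\le\mathcal D+\mathcal G$. Therefore $(1+t)\mathcal D\ge(t-o(t))\cE$, and it remains to fix a small absolute $t$.
\end{proof}

\begin{lemma}\label{shrink}
Let $k_\tau\le(1-\lambda)h_K+\lambda h_L$, for $0\le\tau\le\tau_1$, be positive continuous functions on $S^{n-1}$. Suppose that $\log k_\tau$ is uniformly Lipschitz in $\tau$ and has a left derivative satisfying
$$-\partial_\tau\log k_\tau\le\Lambda\,\varphi\Big(\frac{\min(h_K,h_L)}{k_\tau}\Big)$$
for a constant $\Lambda>0$. Then $\Psi_\lambda(k_\tau)\le e^{C\Lambda\tau}\Psi_\lambda(k_0)$.
\end{lemma}

\begin{proof}
By \eqref{first2} and \eqref{div}, the function $\tau\mapsto\Psi_\lambda(k_\tau)$ is Lipschitz. Apply \eqref{first2} with $h=k_\tau$ and $k=k_{\tau-\epsilon}$, and let $\epsilon\downarrow0$. Together with Lemma \ref{tail} and \eqref{N}, this gives for almost every $\tau$
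$$\frac d{d\tau}\Psi_\lambda(k_\tau)\le-\int\partial_\tau\log k_\tau\,d\cV\le C\Lambda(N_K+N_L)\le C\Lambda\Psi_\lambda(k_\tau).$$
Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
First consider, for $0\le\tau\le\frac12$,
$$k_\tau=\frac{\sqrt{h_Kh_L}}{1+\tau(\cosh\rho-1)}.$$
With $y=e^{-|\rho|}$, the ratio $r=\min(h_K,h_L)/k_\tau$ equals $y+\tau(1-y)^2/2$. So $1-r\ge\frac34(1-y)$, and
$$-\partial_\tau\log k_\tau=\frac{(1-y)^2}{2r}\le\varphi(r).$$
Lemmas \ref{gain} and \ref{shrink} give $\Psi_{1/2}(k_\tau)\le e^{C\tau}(4-c_1)\cE$. Hence there is an absolute $\tau_0\in(0,\frac12]$ with $\Phi(k_{\tau_0})\ge m(\frac12)+\frac12c_1\cE$.

By symmetry we may assume $0<\lambda\le\frac12$. Put $k=h_K^{1-2\lambda}k_{\tau_0}^{2\lambda}$. Concavity gives
\begin{equation}\label{surplus}
\Psi_\lambda(k)\le(4-c_1\lambda)\cE.
\end{equation}
For $0<q\le\tau_0/4$ let $h_q=\big((1-\lambda)h_K^{-q}+\lambda h_L^{-q}\big)^{-1/q}$, and let $h_0=h_K^{1-\lambda}h_L^\lambda\ge k$.

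We claim that $h_q\ge k$ wherever $x=\log(h_L/h_K)\ge0$. Indeed,
$$\log\frac{h_0}{h_q}\le\lambda\int_0^x(1-e^{-qs})\,ds,\qquad
\log\frac{h_0}k=\lambda\int_0^x\frac{\tau_0\sinh(s/2)}{1+\tau_0(\cosh(s/2)-1)}\,ds.$$
The second integrand is at least $1-(1+\tau_0\sinh\frac s2)^{-1}$. This is at least the first integrand, because $e^{qs}-1\le2q(e^{s/2}-1)\le\tau_0\sinh\frac s2$. The claim follows.

Where $h_L<h_K$, put $r=h_L/h_q\le1$ and $\alpha=\lambda r^{-q}\in(0,1)$. Then
\begin{align*}
-\partial_q\log h_q&=\frac1{q^2}\Big(\alpha\log\frac\alpha\lambda+(1-\alpha)\log\frac{1-\alpha}{1-\lambda}\Big)\le\frac{(\alpha-\lambda)^2}{q^2\lambda(1-\lambda)}\\
&\le2\lambda\Big(\frac{r^{-q}-1}q\Big)^2\le8\lambda(r^{-1/2}-1)^2\le8\lambda\varphi(r).
\end{align*}
Since $h_q$ decreases with $q$, the left derivative of $\min(k,h_q)$ vanishes wherever $h_q\ge k$. So Lemma \ref{shrink} applies to the family $\min(k,h_q)$, with $\Lambda=8\lambda$. By \eqref{surplus},
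$$\Psi_\lambda\big(\min(k,h_q)\big)\le e^{C\lambda q}(4-c_1\lambda)\cE\le4\cE$$
for $q\le c_0$, where $c_0\le\tau_0/4$ is a sufficiently small absolute constant. This means that
$$\log V([h_q])\ge\Phi\big(\min(k,h_q)\big)\ge m(\lambda),$$
which is the theorem with $p=-q$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and Corollary \ref{main4}}

In this section $p\in(-c_0,0)$, and $K,L$ are centered with proportional covariance matrices. The passage between the different forms of the inequality follows \cite[Section 3]{BLYZ}. Dilates clearly give equality in \eqref{lpbm} and \eqref{lpm}. For the converse we use the equality case of Minkowski's first inequality \cite{Sch} in the following form: if $h_{K_2}=\alpha h_{K_1}$ almost everywhere for $S_{K_1}$, and $V(K_2)=\alpha^nV(K_1)$, then $K_2$ is a translate of $\alpha K_1$.

\begin{proof}[Proof of Corollary \ref{main4}]
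Suppose $K=\alpha K'$ and $L=\beta L'$, with $\alpha,\beta>0$. Put $s^p=(1-\lambda)\alpha^p+\lambda\beta^p$ and $\lambda'=\lambda\beta^p/s^p$. Then
\begin{equation}\label{scale}
(1-\lambda)\cdot K+_p\lambda\cdot L=s\big((1-\lambda')\cdot K'+_p\lambda'\cdot L'\big).
\end{equation}
So \eqref{lpbm} for $(K,L,\lambda)$ is equivalent to \eqref{lpbm} for $(K',L',\lambda')$, and the same holds for equality. Since $L_p$ combinations commute with invertible linear maps, we may take $K',L'$ isotropic. The inequality then follows from Theorem \ref{main3}, because the geometric mean dominates every mean of negative order.

Suppose equality holds for some $\lambda\in(0,1)$. By \eqref{scale} we may assume $V(K)=V(L)=1$, so that $M=(1-\lambda)\cdot K+_p\lambda\cdot L$ has volume one. For $p'\in(-c_0,p)$, the $L_{p'}$ combination lies in $M$ and has volume at least one. Hence it equals $M$. Thus the means of orders $p$ and $p'$ of $h_K,h_L$ both equal $h_M$ almost everywhere for $S_M$. This forces $h_K=h_L=h_M$ almost everywhere for $S_M$. So $K$ and $L$ are translates of $M$, and being centered, they coincide.
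\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Corollary \ref{main4},
$$V\big((1-\lambda)\cdot K+_p\lambda\cdot L\big)^{\frac pn}\le(1-\lambda)V(K)^{\frac pn}+\lambda V(L)^{\frac pn},$$
with equality at $\lambda=0$. Differentiating there by Aleksandrov's variational lemma \cite[Lemma 7.5.3]{Sch}, we get
$$V(K)^{\frac pn}\int_{S^{n-1}}\Big(\Big(\frac{h_L}{h_K}\Big)^p-1\Big)d\bar V_K\le V(L)^{\frac pn}-V(K)^{\frac pn}.$$
Since $p<0$, this is \eqref{lpm}.

Suppose equality holds. The inequality is also valid for $p'\in(-c_0,p)$, and the power means of a nonconstant function increase strictly with the order. Hence $h_L/h_K=(V(L)/V(K))^{1/n}$ almost everywhere for $S_K$. So $K$ and $L$ are homothetic, and since they are centered, they are dilates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $v=V(L)/V(K)$. The hypothesis gives
$$\int_{S^{n-1}}\Big(\frac{h_L}{h_K}\Big)^pd\bar V_K=\frac1{nV(K)}\int_{S^{n-1}}h_L\,dS_L=v.$$
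By \eqref{lpm}, $v^{1/p}\ge v^{1/n}$, so $v\le1$. Exchanging $K$ and $L$ gives $v=1$. Equality therefore holds in \eqref{lpm}, so $K$ and $L$ are dilates of the same volume. Hence $K=L$.
\end{proof}

\end{document}
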